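\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\bk}{\Bbbk}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\rS}{\mathrm{S}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\bBun}{\overline{\Bun}}
\newcommand{\tBun}{\widetilde{\Bun}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Dist}{\mathrm{Dist}}
\newcommand{\Sat}{\mathsf{Sat}}
\newcommand{\Wt}{\mathsf{Wt}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Kos}{\mathrm{Kos}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\fu}{\check{\mathfrak{u}}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fS}{\mathfrak{S}}
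\newcommand{\Zas}{\mathbf{Z}}
\newcommand{\bZas}{\overline{\mathbf{Z}}}
\newcommand{\oZas}{\mathring{\mathbf{Z}}}
\newcommand{\CF}{\mathbf{F}}
\newcommand{\bCF}{\overline{\mathbf{F}}}
\newcommand{\oCF}{\mathring{\mathbf{F}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bcL}{\overline{\mathcal{L}}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\pH}{{}^{\mathrm{p}}\mathcal{H}}
\newcommand{\rH}{{}^{\mathrm{r}}\mathcal{H}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\simto}{\xrightarrow{\sim}}

\numberwithin{equation}{section}
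\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title[Drinfeld's compactifications in arbitrary characteristic]{Intersection cohomology of Drinfeld's compactifications in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the local intersection cohomology of Zastava schemes and of Drinfeld's compactification $\bBun_B$ is given by the $q$-analogue of Kostant's partition function for every field of coefficients, bad characteristics included. In particular it has no torsion over $\Z$. We also treat the two parabolic compactifications. For $\tBun_P$, the characteristic-$0$ description holds in all characteristics at the level of perverse cohomology. For $\bBun_P$, the characteristic-$0$ formula holds for all $P$ if and only if the characteristic is good.
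\end{abstract}

\maketitle

\section{Introduction}

\subsection{Drinfeld's compactifications}

Fix an algebraically closed field $\F$, a smooth projective curve $C$ over $\F$, and a connected reductive $\F$-group $G$ whose derived subgroup is simply connected. To a Borel subgroup $B$, Drinfeld attached a relative compactification $\bBun_B$ of $\Bun_B$ over $\Bun_G$. Its singularities are modelled by the Zastava schemes. For a coefficient field $\bk$ of characteristic $0$, the stalks of its intersection cohomology complex were computed in~\cite{ffkm,bfgm}. They are encoded by the polynomials $\cP(\mu,q)$ defined by
\[
\sum_\mu \cP(\mu,q)\, y^\mu = \prod_{\gamma} (1-q y^\gamma)^{-1},
\]
where $\gamma$ runs over the positive coroots.

Achar, Dhillon and Riche~\cite{adr} proved that the answer is the same when $\mathrm{char}(\bk)$ is good for $G$. Their argument depends on the Mirkovi\'c--Vilonen conjecture, which is a theorem in good characteristic~\cite{arider,mr} and fails in bad characteristic~\cite{juteau}. They leave the case of bad characteristic open~\cite[Remark~1.2(1)]{adr}.

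Our first result is that \emph{the formula holds for every field $\bk$}; see Corollary~\ref{cor:Borel}. It follows that the stalks and costalks with integral coefficients are torsion free, and that the known formula for the costalks of the Gaitsgory sheaf needs no hypothesis on $\bk$.

\subsection{The parabolic case}

For a parabolic subgroup $P$ with Levi factor $M$ there are two compactifications of $\Bun_P$, related by a proper map $\fr : \tBun_P \to \bBun_P$. Both are treated in~\cite{bfgm} in characteristic $0$, and it is predicted in~\cite[Remark~1.1]{adr} that the results persist in good characteristic. Let $\fu$ be the nilradical of the dual parabolic Lie algebra over $\bk$. We prove the following.
\begin{enumerate}
\item For every $\bk$, the perverse cohomology of the restriction of $\IC_{\tBun_P}$ to the fibers of $\fr$ is given by the symmetric powers of $\fu$, via the geometric Satake equivalence for $M$ (Theorem~\ref{thm:tilde}). In good characteristic the stalks have the same dimensions as in characteristic $0$ (Corollary~\ref{cor:tilde-good}).
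\item In good characteristic the stalks of $\IC_{\bBun_P}$ have the same dimensions as in characteristic $0$ (Theorem~\ref{thm:bar}).
\item For every $G$ and every bad prime, there is a $P$ for which the conclusion of (2) is false (Theorem~\ref{thm:bad}).
\end{enumerate}

\begin{rmk}
In characteristic $0$ the restriction in (1) is the direct sum of its shifted perverse cohomology sheaves. We do not claim such a splitting in general. Nor do we give a general formula for the stalks of $\IC_{\bBun_P}$ in bad characteristic.
\end{rmk}

\subsection{Method and relation with earlier work}

As in~\cite{ffkm,bfgm}, we contract a Zastava scheme onto its zero section and study the resulting complex $\cK$ over a space of divisors. In~\cite{bfgm} its central fiber is identified with a weight space of the enveloping algebra of $\fu$. For $P=B$ and arbitrary $\bk$, the concentration of this fiber in a single degree is~\cite[Proposition~5.15]{adr}. The relation between fusion and the multiplication of functions on the dual unipotent group is also known in characteristic $0$; see~\cite{gaitsgory-Ran,bkk} and, for parabolic subgroups,~\cite{dl}. Parabolic Gaitsgory sheaves with modular coefficients are studied in~\cite{rs}; they are not used here.

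Our replacement for the decomposition theorem, and for the Mirkovi\'c--Vilonen conjecture, is the filtration of $\cK$ by the number of points in the support of a divisor. Its first step consists of primitive elements in a distribution algebra. In any characteristic these form the Lie algebra, and a dimension count then determines the whole filtration.

For $\bBun_P$ we use the open part shared by the two kinds of Zastava schemes. The result for $\tBun_P$ gives the Borel--Moore homology of its central fibers, as an algebra under fusion. A transgression argument, in the spirit of Borel's theorem and of Zeeman's comparison theorem~\cite{zeeman}, recovers the stalks of $\IC_{\bBun_P}$ from this algebra.

\subsection{Contents}

Sections~\ref{sec:prelim} and~\ref{sec:zastava} recall known material. Section~\ref{sec:tilde} treats $\tBun_P$, and hence $\bBun_B$. Section~\ref{sec:bar} treats $\bBun_P$. The algebraic lemma on transgression is proved in Appendix~\ref{sec:app}.

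\section{Preliminaries}
\label{sec:prelim}

\subsection{Group-theoretic data}

Fix $T \subset B \subset P$, with $T$ a maximal torus contained in $M$. Let $U_P^-$ be the unipotent radical of the opposite parabolic. Set $\bY=X_*(T)$, and let $2\rho$, $2\rho_M$ be the sums of the positive roots of $G$ and $M$. Let $\Lambda$ be the quotient of $\bY$ by the coroot lattice of $M$, and $\Lambda_+ \subset \Lambda$ the monoid freely generated by the images of the simple coroots not in $M$. For $\theta \in \Lambda_+$, let $|\theta|$ be the sum of its coordinates, and set $d_\theta = \la \theta, 2\rho-2\rho_M \ra$.

Let $M^\vee \subset G^\vee$ be the dual groups over $\bk$. Let $\fu$ and $\Dist$ be the Lie algebra and the distribution algebra of the unipotent radical of the positive parabolic subgroup with Levi factor $M^\vee$. Both are $M^\vee$-modules, and we write $V_\theta$ for the part of degree $\theta \in \Lambda$ of such a module $V$. We will use two standard facts~\cite[I.7, II.1.12]{jantzen}:
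\begin{equation}
\label{eqn:PBW}
\dim \Dist_\theta = \dim \Sym(\fu)_\theta, \qquad \{\text{primitive elements of } \Dist\} = \fu .
\end{equation}
A \emph{Kostant partition} of $\theta$ is a multiset of weights of $\fu$ whose sum has image $\theta$. Let $\fu_\theta(j)$ be the sum of the weight spaces of $\fu_\theta$ for weights $\gamma$ with $\la \gamma, 2\rho_M \ra = j$. Its dimension $n_{\theta,j}$ does not depend on $\bk$, and $n_{\theta,j}=n_{\theta,-j}$.

\subsection{Sheaves}

We use constructible \'etale sheaves with coefficients in a finite extension $\bk$ of $\F_\ell$ or $\Q_\ell$, with $\ell$ invertible in $\F$. The results extend to algebraic closures of these fields by extension of scalars. When $\F=\C$ they extend to arbitrary fields in the analytic topology, by extension of scalars and the comparison theorem. Characteristic $0$ counts as good. We ignore Tate twists and universal homeomorphisms, and $\D$ denotes Verdier duality.

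We will often use the contraction principle~\cite[\S 5]{bfgm},~\cite{braden}: if a $\Gm$-action contracts $p : Y \to Y'$ onto a section $s$, then $p_! \cong s^!$ and $p_* \cong s^*$ on equivariant complexes.

\subsection{Affine Grassmannians}
\label{ss:Satake}

Let $\Gr^\lambda$, $\rS_\nu$, $\rS^-_\nu$ be the spherical and semiinfinite orbits in $\Gr_G$, and $\Gr^\lambda_M$, $\rS^M_\nu$ their analogues for $M$. Let $\Gr_M^{(\theta)}$ and $\Gr_P^{(\theta)}$ be the components of degree $\theta \in \Lambda$. The following facts hold for all $\bk$; see~\cite{mv,br}.
\begin{enumerate}
\item[(S1)] We have $\dim (\rS_\nu \cap \rS^-_\eta) \leq \la \nu-\eta, \rho \ra$. For $\lambda$ dominant for $M$, we have $\dim (\Gr_M^\lambda \cap \rS^M_\nu) \leq \la \lambda+\nu, \rho_M \ra$.
\item[(S2)] There is a monoidal equivalence $\Sat$ from $M^\vee$-modules to $L^+M$-equivariant perverse sheaves on $\Gr_M$. The total cohomology of $\Sat(V)$ is $V$, and $\sH^\bullet_c(\rS_\nu^M, \Sat(V))$ is the $\nu$-weight space, placed in degree $\la \nu, 2\rho_M \ra$.
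\item[(S3)] For $G$, the standard perverse sheaf $\cI_!(\lambda)$ attached to $\Gr^\lambda$ corresponds to the Weyl module with extremal weight $\lambda$. Its $\nu$-weight space is the top compactly supported cohomology of $\Gr^\lambda \cap \rS_\nu$.
\item[(S4)] Restriction from $G^\vee$ to $M^\vee$ corresponds to the constant term functor: $*$-restriction to $\Gr_P^{(\theta)}$ followed by $!$-pushforward to $\Gr_M^{(\theta)}$ and the shift $[d_\theta]$. The same construction over a power of the curve commutes with fusion, and this gives the monoidal structure of the functor.
\end{enumerate}

For $V$ of degree $\theta \in \Lambda_+$ we set $\sS(V)=\Sat(V)[-d_\theta]$. The $\nu$-weight space then sits in the even degree $\la \nu,2\rho \ra$. So the geometric symmetry of a fusion product $\sS(V_1) * \cdots * \sS(V_n)$ is the permutation of tensor factors, without signs.

\section{Zastava schemes}
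\label{sec:zastava}

\subsection{Definition and main properties}

We refer to~\cite{bg,bfgm} for the definition of $\fr : \tBun_P \to \bBun_P$. For $P=B$ it is an isomorphism. An $\F$-point of $\bBun_P$ amounts to a $P$-torsor and a $\Lambda_+$-valued divisor $\sum_i \theta_i x_i$, called its \emph{defect}. The fiber of $\fr$ over it is $\prod_i \Gr_M^{+,\theta_i}$, where $\Gr_M^{+,\theta} \subset \Gr_M^{(\theta)}$ is a projective $L^+M$-stable subscheme.

Let $X=\mathbb{A}^1 \subset \mathbb{P}^1$, and let $X^\theta$ be the affine space of $\Lambda_+$-valued divisors of degree $\theta$ on $X$. Let $\Delta \subset X^\theta$ consist of the divisors $\theta \cdot x$. We write $0$ for $\theta \cdot 0$, and a subscript $0$ for fibers over this point.

For the curve $\mathbb{P}^1$, consider the open parts of $\tBun_P \times_{\Bun_G} \Bun_{U_P^-}$ and of $\bBun_P \times_{\Bun_G} \Bun_{U_P^-}$ where the two reductions are generically transverse. Failure of transversality defines a $\Lambda_+$-valued divisor. Requiring it to lie in $X^\theta$, we obtain the Zastava schemes $\fr : \Zas^\theta \to \bZas{}^\theta$. They share a dense open subscheme $\oZas^\theta$, where the defect vanishes. The fibers of these three schemes over $0$ are denoted $\CF^\theta$, $\bCF{}^\theta$, $\oCF^\theta$.

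We need the following geometric facts, which do not involve $\bk$. See~\cite[\S\S 2, 3, 5]{bfgm} and~\cite{bfgm-err}, together with~\cite[\S 2]{bfg} for $\bZas{}^\theta$.
\begin{enumerate}
\item[(Z1)] There are maps $\Zas^\theta \xrightarrow{p} \Mod^\theta \xrightarrow{\pi} X^\theta$ and $\bar p : \bZas{}^\theta \to X^\theta$ with $\pi p = \bar p \fr$. Here $\Mod^\theta$ is closed in the Beilinson--Drinfeld Grassmannian of $M$, is projective over $X^\theta$, and $\Mod^\theta_0=\Gr_M^{+,\theta}$. The affine group of $X$ and the group of $M$-valued arcs along the divisor act on all these schemes. A central cocharacter of $M$ contracts $p$ and $\bar p$ onto sections $s$ and $\bar s$.
\item[(Z2)] All these data factorize over disjoint divisors.
\item[(Z3)] The scheme $\oZas^\theta$ is smooth of dimension $d_\theta$. If $\theta=\theta''+\theta'$, the locus in $\bZas{}^\theta$ where the defect has degree $\theta'$ is $\oZas^{\theta''} \times X^{\theta'}$. Its preimage in $\Zas^\theta$ is the twisted product $\oZas^{\theta''} \mathbin{\widetilde{\times}} \Mod^{\theta'}$, on which $p$ is the composition of modifications of $M$-torsors. For $\theta'=\theta$ these loci are the images of $\bar s$ and $s$.
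\item[(Z4)] Inside the Beilinson--Drinfeld Grassmannian of $G$, the scheme $\oZas^\theta$ is the intersection of the Grassmannian of $U_P^-$ with the part of the Grassmannian of $P$ whose local degrees are given by the divisor. On it, $p$ is induced by $P \to M$. In particular $\oCF^\theta = \Gr_{U_P^-} \cap \Gr_P^{(\theta)}$. This intersection is empty if $\theta \notin \Lambda_+$.
\item[(Z5)] Let $y$ be an $\F$-point of $\bBun_P$ (for any $C$) or of $\bZas{}^\theta$, with defect $\sum_i \theta_i x_i$. There is a pointed scheme with smooth pointed maps to this space, based at $y$, and to $\prod_i \bZas{}^{\theta_i}$, based at $(\bar s(0))_i$. These maps preserve the type of the defect. The two pullbacks of $\fr$ are isomorphic, compatibly with the description of its fibers.
\end{enumerate}

Let us recall why (Z5) holds for both compactifications at once. Given $y \in \bBun_P$, one chooses a reduction to the opposite parabolic $P^-$ which is transverse to the $P$-reduction at the $x_i$, and at which $\Bun_{P^-} \to \Bun_G$ is smooth~\cite{bfgm-err}. This lifts $y$ to a Zastava space relative to $\Bun_M$. Locally in the smooth topology, that space is a product of $\Bun_M$ with an absolute Zastava scheme. Factorization then splits off a factor $\oZas^\eta$, and \'etale coordinates at the $x_i$ replace $C$ by $X$. Each step is compatible with $\fr$. The same product decomposition relates a point of $\bZas{}^\theta$ to a point of $\bBun_P$. For $P=B$, details are in~\cite[Lemmas~4.7 and~5.5]{adr}.

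We set $\cL^\theta = \IC_{\Zas^\theta}[-d_\theta]$ and $\bcL{}^\theta = \IC_{\bZas{}^\theta}[-d_\theta]$; both restrict to $\bk$ on $\oZas^\theta$. We define $\cL$ on $\tBun_P$ and $\bcL$ on $\bBun_P$ with the same normalization. These complexes are compatible with smooth pullback and with exterior products, hence with (Z2) and (Z5).

\subsection{Relative perverse sheaves}
\label{ss:relative}

Complexes on $\Mod^\theta$ and its base changes will always be equivariant for the arc group of $M$. A map of bases and the induced map on $\Mod^\theta$ are denoted by the same letter.

By~\cite[Theorem~1.1]{hs}, there is a t-structure in which $\cA$ is in degrees $\leq 0$, resp.~$\geq 0$, if and only if $\cA[d_\theta]$ is in perverse degrees $\leq 0$, resp.~$\geq 0$, on every geometric fiber. We write $\rH^n$ for its cohomology functors. Base change and finite pushforward along the base are t-exact. For a locally closed immersion $j$ of bases, $j_*$ and $j^!$ are left t-exact by adjunction.

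Suppose the base is smooth and $\cA$ is a universally locally acyclic (ULA) object of the heart, for instance a fusion product. Its $!$-restriction over a smooth subvariety of codimension $r$ is in degree $2r$. Hence
\begin{equation}
\label{eqn:ULA}
\cA \simto \rH^0(j_* j^* \cA) \quad \text{for any dense open immersion $j$ of bases.}
\end{equation}

Let $\rS^M_\nu \subset \Mod^\theta$ also denote the relative semiinfinite orbit of total degree $\nu$, and set
\[
\Wt(\cA) = \bigoplus_{\nu} \pi_! (\cA_{|\rS^M_\nu}) [\la \nu,2\rho \ra].
\]
By (S2) this functor is conservative, and t-exact for the standard t-structure on the base. It commutes with $*$-pullback and finite pushforward along the base. By Braden's theorem in families~\cite{braden,richarz} it also commutes with $!$-pullback. It sends $\sS(V_1) * \cdots * \sS(V_n)$ to the constant sheaf with stalk $V_1 \otimes \cdots \otimes V_n$. The opposite Borel subgroup of $M$ gives a functor $\Wt^-$ with the same properties, and Braden's theorem gives
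\begin{equation}
\label{eqn:Wt-dual}
\Wt((\D \cA)[-2d_\theta]) \cong \D\, \Wt^-(\cA).
\end{equation}

\section{The compactification \texorpdfstring{$\tBun_P$}{Bun-tilde}}
\label{sec:tilde}

In this section $\bk$ is arbitrary and $\theta \neq 0$. We study the complex
\[
\cK^\theta := s^! \cL^\theta \cong p_! \cL^\theta \quad \text{on } \Mod^\theta .
\]

\subsection{Concentration in one degree}

Let $j_n : X^\theta_n \to X^\theta$ be the inclusion of the divisors whose support has exactly $n$ points. For each sequence $\underline\theta=(\theta_1, \dots, \theta_n)$ of nonzero elements of $\Lambda_+$ with sum $\theta$, we have the finite map
\[
\sigma_{\underline\theta} : X^n \to X^\theta, \qquad (x_i) \mapsto \textstyle\sum_i \theta_i x_i .
\]
The preimage of $X_n^\theta$ is the locus of distinct points. Over $X^\theta_n$, the disjoint union of these maps is an $\fS_n$-torsor. By (Z2), the pullback of $j_n^! \cK^\theta$ to this torsor is given by the exterior products of the complexes $j_1^! \cK^{\theta_i}$.

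\begin{lem}
\label{lem:lower}
The complex $\cK^\theta$ is in degrees $\geq 0$. The cohomology sheaves of $\bar s^! \bcL{}^\theta \cong \bar p_! \bcL{}^\theta$ are in degrees $\geq d_\theta$.
\end{lem}

\begin{proof}
The image of $s$ is disjoint from $\oZas^\theta$, so $j_1^! \cK^\theta[d_\theta]$ is in perverse degrees $\geq 1$. By translation invariance, this complex on $X \times \Gr_M^{+,\theta}$ is pulled back from the second factor. Hence $j_1^! \cK^\theta$ is in degrees $\geq 0$ for the relative t-structure. By factorization the same holds for each $j_n^! \cK^\theta$. Finally, $\cK^\theta$ is an iterated extension of the objects $j_{n*} j_n^! \cK^\theta$. The second assertion is proved in the same way, using the standard t-structure on $X^\theta$.
\end{proof}

\begin{prop}
\label{prop:heart}
The complex $p_! \bk_{\oZas^\theta}$ is in degrees $\leq 0$, the complex $\cK^\theta$ is in the heart, and the natural map induces $\rH^0(p_! \bk_{\oZas^\theta}) \simto \cK^\theta$.
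\end{prop}

\begin{proof}
By Lemma~\ref{lem:lower}, it suffices to prove the first claim and to show that the cone of $p_! \bk_{\oZas^\theta} \to \cK^\theta$ is in degrees $\leq -2$. By factorization we may work over $0$, and we may apply $\Wt$. The first claim follows from (S1), since $\oCF^\theta \cap p^{-1}(\rS^M_\nu) \subset \rS^-_0 \cap \rS_\nu$.

For the second we use (Z3) to cut $(\CF^\theta \smallsetminus \oCF^\theta) \cap p^{-1}(\rS^M_\nu)$ into pieces
\[
\bigl( \oCF^{\theta''} \cap p^{-1}(\rS^M_{\nu''}) \bigr) \mathbin{\widetilde\times} \bigl( \Gr_M^{\lambda} \cap \rS^M_{\nu'} \bigr),
\]
where $\nu''+\nu'=\nu$, and $\lambda$ is dominant for $M$ and has degree $\theta' \neq 0$. Such a piece has dimension at most $\la \nu'',\rho \ra + \la \lambda+\nu', \rho_M \ra$.

By (Z5), the stalks of $\cL^\theta$ on it are those of $\cL^{\theta'}$ on $s(\Gr_M^\lambda)$. The locus $s(X \times \Gr_M^\lambda)$ is homogeneous, so the support condition for $\IC_{\Zas^{\theta'}}$ puts these stalks in degrees $\leq d_{\theta'}-2-\la \lambda,2\rho_M \ra$. The compactly supported cohomology of the piece therefore vanishes above degree
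\[
\la \nu'',2\rho \ra + \la \nu',2\rho_M \ra + d_{\theta'} - 2 = \la \nu, 2\rho \ra - 2. \qedhere
\]
\end{proof}

\subsection{Central fiber}

Choose $\lambda \in \bY$ orthogonal to the roots of $M$, and sufficiently negative on the other simple roots. Let $V(\lambda)$ be the Weyl module of $G^\vee$ generated by a lowest weight vector $v_\lambda$. The map $u \mapsto u v_\lambda$ is a surjection
\begin{equation}
\label{eqn:Dist-Weyl}
\Dist_{\theta'} \to V(\lambda)_{\lambda+\theta'} \otimes \bk_{-\lambda}
\end{equation}
of $M^\vee$-modules. By Weyl's character formula, we may assume that it is bijective whenever $|\theta'| \leq |\theta|$.

The orbit $O^\lambda = L^+U_P^- \cdot [z^\lambda]$ is open in $\Gr^\lambda$, and equals both $\overline{\Gr^\lambda} \cap z^\lambda \Gr_{U_P^-}$ and $\overline{\Gr^\lambda} \cap \rS^-_\lambda$. As $\lambda$ decreases, the schemes $z^{-\lambda} O^\lambda$ exhaust $\Gr_{U_P^-}$. Since $\oCF^{\theta'}$ is of finite type, we may also assume that
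\[
z^\lambda \oCF^{\theta'} = O^\lambda \cap \Gr_P^{(\lambda+\theta')} \quad \text{whenever } |\theta'| \leq |\theta| .
\]
The restriction of $\cI_!(\lambda)$ to $O^\lambda$ is a shifted constant sheaf. Applying (S4) to the adjunction map for this open subset, and translating back by $z^{-\lambda}$, we obtain a morphism
\[
\phi_\lambda : \cK^\theta_0 = \rH^0(p_! \bk_{\oCF^\theta}) \to \sS(\Dist_\theta).
\]

\begin{lem}
\label{lem:fiber}
The morphism $\phi_\lambda$ is an isomorphism.
\end{lem}

\begin{proof}
By (S3), on the $\nu$-weight space $\phi_\lambda$ is the map on $\sH_c^{\la \nu,2\rho \ra}$ induced by the open embedding $O^\lambda \cap \rS_{\lambda+\nu} \subset \Gr^\lambda \cap \rS_{\lambda+\nu}$. The complement is contained in finitely many intersections $\rS^-_\eta \cap \rS_{\lambda+\nu}$, with $\eta-\lambda$ a nonempty sum of positive coroots. By (S1) its dimension is less than $\la \nu,\rho \ra$.
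\end{proof}

We identify $\cK^\theta_0$ with $\sS(\Dist_\theta)$ by means of $\phi_{2\lambda}$. Let $\cK^\theta_{\leq n}$ be the largest subobject of $\cK^\theta$ supported over the divisors with at most $n$ points in their support. The object $\cK^\theta_{\leq 1}$ is invariant under translations. It is therefore the constant family over $\Delta$ with fiber $\sS(\fp_\theta)$, for some $M^\vee$-submodule $\fp_\theta \subset \Dist_\theta$.

\begin{lem}
\label{lem:primitive}
We have $\fp_\theta \subset \fu_\theta$.
\end{lem}

\begin{proof}
We work in the Grassmannians over the affine line with coordinate $t$ which classify modifications at $0$ and $t$. Let $Y$ be the intersection of the Grassmannian of $U_P^-$ with the part of total degree $\theta$ of the Grassmannian of $P$. Let $W \subset \mathbb{A}^1 \times X^\theta$ be the union of the lines
\[
W_{\theta_1,\theta_2} = \{ (t, \theta_1 \cdot 0 + \theta_2 \cdot t) \}, \qquad \theta_1+\theta_2=\theta .
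\]
These lines meet only at $t=0$. By (Z4) we have $Y = \oZas^\theta \times_{X^\theta} W$. Moreover $\Mod^\theta \times_{X^\theta} W$ is closed in the Grassmannian of $M$ over $\mathbb{A}^1$. By Proposition~\ref{prop:heart}, $\rH^0(p_! \bk_Y)$ is the pullback $\cK_W$ of $\cK^\theta$ to this closed subscheme.

Consider the fusion product $\cI_!(\lambda) * \cI_!(\lambda)$. Inside its support, the translate of the Grassmannian of $U_P^-$ by the loop $z^\lambda (z-t)^\lambda$ cuts out an open subset $O$. Its fibers are $O^\lambda \times O^\lambda$ for $t \neq 0$ and $O^{2\lambda}$ for $t=0$. The convolution map is bijective over $O$, so the fusion product is a shifted constant sheaf there. By the choice of $\lambda$, the translate of $Y$ is contained in $O$. Repeating the construction of $\phi_\lambda$, and using (S4) and~\eqref{eqn:Dist-Weyl}, we obtain
\[
\phi : \cK_W \to \bigoplus_{\theta_1+\theta_2=\theta} \sS(\Dist_{\theta_1}) * \sS(\Dist_{\theta_2}).
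\]

At $t=0$, this map is induced by a morphism $\cI_!(2\lambda) \to \cI_!(\lambda) \star \cI_!(\lambda)$ which is an isomorphism over $\Gr^{2\lambda}$. The corresponding map $V(2\lambda) \to V(\lambda) \otimes V(\lambda)$ sends $v_{2\lambda}$ to a nonzero multiple of $v_\lambda \otimes v_\lambda$. So, up to a nonzero scalar, the fiber of $\phi$ at $t=0$ is the comultiplication of $\Dist$.

Suppose that $\theta_1$ and $\theta_2$ are both nonzero. The corresponding summand of the target is supported over $W_{\theta_1,\theta_2}$, whereas the pullback of $\cK^\theta_{\leq 1}$ is supported over $W_{\theta,0} \cup W_{0,\theta}$. The induced map between these two objects vanishes for $t \neq 0$, hence vanishes by~\eqref{eqn:ULA}. Thus the elements of $\fp_\theta$ are primitive, and we conclude by~\eqref{eqn:PBW}.
\end{proof}

\subsection{The filtration by supports}

Set $\fp=\bigoplus_{\theta \neq 0} \fp_\theta$ and
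\[
\cT_n = \bigoplus_{\underline\theta} (\sigma_{\underline\theta})_* \bigl( \sS(\fp_{\theta_1}) * \cdots * \sS(\fp_{\theta_n}) \bigr), \qquad \cS_n = (\cT_n)^{\fS_n},
\]
where invariants are taken in the heart.

Choose a basis of $\fp$ consisting of weight vectors. For a multiset $\kappa$ of $n$ basis vectors of total degree $\theta$, set $X^\kappa = \prod_b X^{(\kappa(b))} \cong \mathbb{A}^n$, and let $\sigma_\kappa : X^\kappa \to X^\theta$ be the natural finite map. The $\fS_m$-invariants in the direct image of $\bk$ under $X^m \to X^{(m)}$ form the constant sheaf. Since $\Wt$ is exact, we deduce that
\begin{equation}
\label{eqn:WtS}
\Wt(\cS_n) \cong \bigoplus_\kappa (\sigma_\kappa)_* \bk_{X^\kappa}.
\end{equation}
The same formula holds for $\Wt^-$.

\begin{prop}
\label{prop:filtration}
We have $\fp=\fu$, and $\cK^\theta_{\leq n} / \cK^\theta_{\leq n-1} \cong \cS_n$ for all $n$. In particular, the multisets $\kappa$ in~\eqref{eqn:WtS} are the Kostant partitions of $\theta$ with $n$ parts.
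\end{prop}

\begin{proof}
By Lemma~\ref{lem:lower} and factorization, the pullback of $j_n^* \cK^\theta_{\leq n} = \rH^0(j_n^! \cK^\theta)$ to the $\fS_n$-torsor over $X^\theta_n$ is given, equivariantly, by the exterior products of the $\sS(\fp_{\theta_i})$. Hence $j_n^* \cK^\theta_{\leq n} \cong j_n^* \cS_n$.

By~\eqref{eqn:ULA} we have $\cT_n = \rH^0(j_{n*} j_n^* \cT_n)$. The functor $\rH^0 j_{n*} j_n^*$ is left exact, so the same holds for $\cS_n$. Adjunction now provides a map $\cK^\theta_{\leq n} \to \cS_n$, whose kernel is $\cK^\theta_{\leq n-1}$.

We compare stalks of $\Wt$ at a divisor $\sum_i \theta_i x_i$. For $\cK^\theta$ the dimension is $\prod_i \dim \Sym(\fu)_{\theta_i}$, by Lemma~\ref{lem:fiber} and~\eqref{eqn:PBW}. For $\bigoplus_n \cS_n$ it is $\prod_i \dim \Sym(\fp)_{\theta_i}$, by~\eqref{eqn:WtS}. The embeddings just constructed show that the first number is at most the second. Lemma~\ref{lem:primitive} gives the opposite inequality. So $\fp=\fu$, and the embeddings are isomorphisms.
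\end{proof}

\begin{thm}
\label{thm:tilde}
Let $\bk$ be arbitrary, and let $\cM_\theta$ be the restriction of $\IC_{\Zas^\theta}$ to $s(\Gr_M^{+,\theta})$. The odd perverse cohomology sheaves of $\cM_\theta$ vanish, and
\[
\pH^{-2n}(\cM_\theta) \cong \D\, \Sat \bigl( \Sym^n(\fu)_\theta \bigr) \quad \text{for all } n.
\]
If $y \in \bBun_P(\F)$ has defect $\sum_i \theta_i x_i$, the restriction of $\cL$ to $\fr^{-1}(y)$ is the exterior product of the complexes $\cM_{\theta_i}[-d_{\theta_i}]$.
\end{thm}

\begin{proof}
The last assertion follows from (Z5). Let $i$ be the inclusion of the point $0 \in X^\theta$. We have $\D \cM_\theta = i^! \cK^\theta[d_\theta]$, so by Proposition~\ref{prop:filtration} it suffices to show that
\[
i^! \cS_n \cong \sS(\Sym^n(\fu)_\theta)[-2n].
\]
By~\eqref{eqn:WtS}, $\Wt(i^! \cS_n) = \bigoplus_\kappa \bk[-2n]$. Hence $i^! \cS_n = \sS(V)[-2n]$ for a module $V$ of dimension $\dim \Sym^n(\fu)_\theta$.

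Since fusion products are ULA, we have $i^! \cT_n = \sS((\fu^{\otimes n})_\theta)[-2n]$, with $\fS_n$ permuting the factors. The map $N=\sum_{w \in \fS_n} w : \cT_n \to \cS_n$ is invariant, so it induces a morphism $\Sym^n(\fu)_\theta \to V$.

The sheaf $\Wt(\cT_n)$ is a sum of direct images of $\bk_{X^n}$, indexed by the orderings of the multisets $\kappa$. On each summand, $\Wt(N)$ is induced by the trace map of the finite flat morphism $f : X^n \to X^\kappa$. This trace map is Verdier dual to the unit $\bk \to f_* \bk$. The unit is an isomorphism on stalks at the origin, whose preimage is a single point. So the trace is an isomorphism on costalks there. It follows that $\Sym^n(\fu)_\theta \to V$ is surjective, hence bijective.
\end{proof}

\subsection{Applications}

\begin{cor}
\label{cor:Borel}
Assume that $P=B$, and let $\bk$ be arbitrary.
\begin{enumerate}
\item At a point of $\bBun_B$ or of a Zastava scheme with defect $\sum_i \mu_i x_i$, we have
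\[
\sum_m \dim \cH^m(\cL)_y \cdot q^{m} = \prod_i q^{\la \mu_i, 2\rho \ra}\, \cP(\mu_i,q^{-2}).
\]
Equivalently, the polynomials $P^\mu$ of~\cite[\S 5.1]{adr} equal $q^{-1} \cP(\mu,q^2)$.
\item The stalks and costalks of the intersection cohomology complexes of these spaces with coefficients in $\Z_\ell$, or in $\Z$ when $\F=\C$, are free, and their ranks are those found over a field.
\item The formula of~\cite[Theorem~5.8(2)]{adr} for the costalks of the Gaitsgory sheaf holds for all $\bk$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) is Theorem~\ref{thm:tilde} for $M=T$, combined with (Z5).

For (2), the complexes are constructible for the natural stratifications over every field~\cite[Theorem~5.6]{adr}. By~\cite[Proposition~A.3]{adr}, if this holds over all residue fields of a principal ideal domain, with stalk dimensions independent of the residue field, then the integral stalks and costalks are free of the same ranks. For $\bBun_B$ we apply this on smooth charts.

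For (3), \cite[Theorem~5.9]{adr} and the computation in the proof of~\cite[Corollary~5.11]{adr} show, for any $\bk$, that the Poincar\'e polynomial of the costalk along $\rS_{-\mu}$ is $q P^\mu$ for $\mu \neq 0$.
\end{proof}

\begin{cor}
\label{cor:tilde-good}
If $\mathrm{char}(\bk)$ is good for $G$, the cohomology groups of the stalks of $\IC_{\tBun_P}$ have the same dimensions as in characteristic $0$.
\end{cor}

\begin{proof}
Let $G'$ be a group with the same root system as $G^\vee$ which is a product of general linear groups and of simply connected simple groups not of type $A$. Its Lie algebra $\mathfrak{g}'$ is self-dual. The module $\Sym(\mathfrak{g}')$ has a good filtration, which implies the same for its restriction to a Levi subgroup~\cite[II.4.22, II.4.24]{jantzen}. So the direct summand $\Sym^n(\fu)_\theta$ has a good filtration over $M^\vee$.

Thus $\pH^{-2n}(\cM_\theta)$ is filtered by standard sheaves on $\Gr_M$, with multiplicities independent of $\bk$. By~\cite{arider,mr}, the stalks of these sheaves have the same dimensions as in characteristic $0$. In particular they lie in degrees congruent to $d_\theta$ modulo $2$, so all connecting maps vanish.
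\end{proof}

\section{The compactification \texorpdfstring{$\bBun_P$}{Bun-bar}}
\label{sec:bar}

\subsection{Fusion algebras}

Let $(\cN^\theta)_{\theta \in \Lambda_+}$ be a factorizable family of complexes on the spaces $X^\theta$, equivariant for the affine group. For a divisor $D=\sum_i \theta_i x_i$, with the $x_i$ distinct, the contraction principle gives a specialization map
\[
\cN^\theta_0 \xleftarrow{\sim} R\Gamma(X^\theta,\cN^\theta) \to \cN^\theta_D \cong \bigotimes_i \cN^{\theta_i}_0 .
\]
Its transpose is a product on the complexes $K_\theta = (\cN^\theta_0)^*$.

On cohomology the product does not depend on the $x_i$, because the cohomology sheaves of $\cN^\theta$ are constant on the connected space of such sequences. Since specialization is transitive, $\bigoplus_\theta \sH^\bullet(K_\theta)$ is an associative graded-commutative algebra. We call it the \emph{fusion algebra} of $\cN$. The construction is functorial, so a factorizable filtration gives filtered products. In weight $\theta \neq 0$, the space of indecomposables is dual to the space of sections of $\cH^\bullet(\cN^\theta)$ supported on $\Delta$.

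\begin{lem}
\label{lem:poly}
Assume that each $\cN^\theta$ is an iterated extension of even shifts of the sheaves $(\sigma_\kappa)_* \bk$, one for each Kostant partition $\kappa$ of $\theta$. Then the fusion algebra is polynomial, with $\dim \fu_\theta$ generators of weight $\theta$.
\end{lem}

\begin{proof}
By parity, $\cH^\bullet(\cN^\theta)$ is filtered by the sheaves $(\sigma_\kappa)_* \bk$. So the algebra is commutative and has the same $\Lambda_+$-graded dimension as $\Sym(\fu)$. If $\kappa$ has more than one part, $(\sigma_\kappa)_* \bk$ has no nonzero section supported on $\Delta$. Hence at most $\dim \fu_\theta$ generators are needed in weight $\theta$. Comparing dimensions proves the claim.
\end{proof}

We will use the two families $\bar p_! \bcL{}^\theta$ and $\Wt(p_! \cL^\theta)$, whose dual stalks we denote by $K_\theta$ and $K'_\theta$. Let $\Fil^m$ be the dual of the contribution of the closed locus where the degree $\theta'$ of the defect satisfies $|\theta'| \geq m$. Following Appendix~\ref{sec:app}, we set
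\[
\sR = \bigoplus_\theta \sH^\bullet(\gr^0 K_\theta), \quad \sA = \bigoplus_\theta \sH^\bullet(\Fil^{|\theta|} K_\theta), \quad \sB = \bigoplus_\theta \sH^\bullet(K_\theta),
\]
and define $\sR'$, $\sA'$, $\sB'$ similarly. Thus $\sA_\theta$ is dual to the stalk of $\bcL{}^\theta$ at $\bar s(0)$, which we want to compute, and
\[
\sR_\theta = \sH^\bullet_c(\oCF^\theta,\bk)^*, \qquad
\sR'_\theta = \bigoplus_\nu \sH_c^{\bullet+\la \nu,2\rho\ra} (\oCF^\theta \cap p^{-1}(\rS^M_\nu),\bk)^* .
\]

\begin{lem}
\label{lem:Kunneth}
The multiplication maps $\sR \otimes \sA \to \sH^\bullet(\gr\, K)$ and $\sR' \otimes \sA' \to \sH^\bullet(\gr\, K')$ are bijective.
\end{lem}

\begin{proof}
Fix $\theta=\theta''+\theta'$, with both terms nonzero. By (Z3), the contribution of the locus where the defect has degree $\theta'$ is the direct image of a dilation-equivariant complex $\cN'$ on $X^{\theta''} \times X^{\theta'}$. The multiplication map is transposed to the specialization from the stalk of $\cN'$ at $(0,0)$ to its stalk at $(0,\theta' \cdot 1)$. So it suffices to show that $\cN'$ has constant cohomology sheaves on the line $\{(0,\theta' \cdot t)\}$.

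Let $Y=\oZas^{\theta''} \times X \subset \bZas{}^\theta$ be the locus where the defect has the form $\theta' \cdot t$. Let $Y^\circ \subset Y$ be the dense open subset where $t$ avoids the divisor of the first factor. The cohomology sheaves of $\bcL{}^\theta_{|Y}$ are locally constant by (Z5), and constant on $Y^\circ$ by (Z2). As $Y$ is smooth, they are constant. Pushing forward from $\oCF^{\theta''} \times X$ to $X$ settles the case of $K$.

Similarly, by (Z5) the relative perverse cohomology sheaves of $\cL^\theta$ on $\fr^{-1}(Y) \to Y$ are ULA. Over $Y^\circ$, by (Z2), they are twisted products of the constant sheaf with the sheaves $\pH^m(\cM_{\theta'})$. By~\eqref{eqn:ULA} this description holds over all of $Y$. Therefore, on our line, $\cN'$ is an iterated extension of shifts of the images under $\Wt$ of the fusion products of $\pH^{m'}(p_! \bk_{\oCF^{\theta''}})$ with $\pH^m(\cM_{\theta'})$. These images are constant. Since $\sH^1(\mathbb{A}^1,\bk)=0$, the claim follows.
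\end{proof}

We call an algebra \emph{free} if it is the tensor product of a polynomial algebra on even generators and an exterior algebra on odd generators.

\begin{rmk}
\label{rmk:squares}
Suppose that $\sR$, or $\sR'$, has the same graded dimension over $\bk$ as over $\Q_\ell$. This algebra is defined using constant sheaves, so it has a version over $\Z_\ell$, which is then torsion free. Consequently its odd elements have square zero, even if $\mathrm{char}(\bk)=2$.
\end{rmk}

\begin{prop}
\label{prop:Rprime}
The algebra $\sB'$ is polynomial and concentrated in degree $0$, and its space of indecomposables is $\fu^*$. We have $\sR' = \sB' \otimes \bigwedge \Xi$, where $\Xi$ is in degree $1$ and has a basis vector of $\bY$-weight $\gamma$ for each weight $\gamma$ of $\fu$.
\end{prop}

\begin{proof}
The algebra $\sB'$ is the fusion algebra of $\Wt(\cK)$. Its description follows from Proposition~\ref{prop:filtration} and Lemma~\ref{lem:poly}. The algebra $\sA'$ is the fusion algebra of $\Wt(s^* \cL)$. By~\eqref{eqn:Wt-dual} and Proposition~\ref{prop:filtration}, this complex is an iterated extension of the complexes $\D (\sigma_\kappa)_* \bk = (\sigma_\kappa)_* \bk[2n]$, where $n$ is the number of parts of $\kappa$. So $\sA'$ is polynomial as well. By Theorem~\ref{thm:tilde}, its generators are in degree $2$ and have the weights of $\fu$. Now apply Lemma~\ref{lem:transgression}(1) with $\delta=0$, and then Remark~\ref{rmk:squares}.
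\end{proof}

\subsection{The determinant line bundle}

Let $c$ be the first Chern class of the line bundle on the neutral component of $\Gr_G$ which is the ample generator for each simple factor. For $\theta \in \Lambda_+$ we restrict it to $\Gr_M^{(\theta)}$. By~\cite[\S 5]{yz}, applied to the simple factors of $M$, it acts on $V=\sH^\bullet(\Gr_M,\sS(V))$ as the element
\[
e = \sum_{i} r_i e_i \in \mathrm{Lie}(M^\vee).
\]
Here the $e_i$ are Chevalley generators for the simple roots of $M^\vee$. The integer $r_i \in \{1,2,3\}$ is the squared length of the corresponding coroot of $G$, with short coroots normalized to have length $1$. (The proof in~\cite{yz} is written over $\C$; it evaluates $c$ on Schubert curves, and applies over any $\F$.)

Consider the following condition on $P$ and $\bk$:
\begin{enumerate}
\item[(L)] for all $\theta$, the map $\mathrm{ad}(e) : \fu_\theta(j) \to \fu_\theta(j+2)$ is injective for $j \leq -1$ and surjective for $j \geq -1$.
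\end{enumerate}

\begin{lem}
\label{lem:L}
Condition {\rm (L)} holds if $\mathrm{char}(\bk)$ is good for $G$.
\end{lem}

\begin{proof}
The condition is unchanged if we replace $G^\vee$ by the group $G'$ from the proof of Corollary~\ref{cor:tilde-good}, whose Lie algebra has a nondegenerate invariant form. The $r_i$ are invertible in $\bk$. So $e$ is regular nilpotent in the Levi subalgebra, and $2\rho_M$ is an associated cocharacter. In good characteristic, the centralizer of a nilpotent element lies in nonnegative degrees for an associated cocharacter; see~\cite[Theorem~2.3]{premet} or~\cite[\S 5.8]{jantzen-nilp}. This gives injectivity on $\mathfrak{g}'$ for $j \leq -1$, and surjectivity for $j \geq -1$ follows by duality. Finally, $\fu_\theta$ is a graded $\mathrm{ad}(e)$-stable direct summand of $\mathfrak{g}'$.
\end{proof}

\begin{lem}
\label{lem:c-zero}
The class $p^* c \in \sH^2(\oCF^\theta,\bk)$ is zero.
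\end{lem}

\begin{proof}
We use (Z4). A central cocharacter of $M$ contracts $\Gr_P$ onto $\Gr_M$. This gives an $\mathbb{A}^1$-homotopy between $p$ and the embedding $\oCF^\theta \to \Gr_G$. The inverse cocharacter contracts $\Gr_{U_P^-}$ to a point, so this embedding is also homotopic to a constant map.
\end{proof}

\begin{prop}
\label{prop:R}
Assume {\rm (L)}. Then $\sR$ is free. For each $\theta \neq 0$ and $j \geq 0$, it has $n_{\theta,j}-n_{\theta,j+2}$ even generators of weight $\theta$ and degree $-d_\theta-j$, and as many odd generators of weight $\theta$ and degree $-d_\theta+j+1$. There are no other generators.
\end{prop}

\begin{proof}
Filter $\Mod^\theta$ by the closed subsets $\bigcup_{\la \nu,\rho \ra \leq t} \rS^M_\nu$. This filtration is factorizable, so we obtain a multiplicative spectral sequence with $E_1=\sR'$ which converges to $\sR$. Consider an element of $\sR'_\theta$ of degree $m$ and $\bY$-weight $\nu$, and set $j=\la \nu,2\rho_M \ra$. Its total degree in the spectral sequence is $m-j-d_\theta$. The differential $\partial_r$ lowers $j$ by $2r$, hence lowers $m$ by $2r-1$.

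By Proposition~\ref{prop:Rprime}, $(E_1,\partial_1)$ is the Koszul complex of a map $\partial_1 : \Xi \to \sB'$. Composing with the projection to indecomposables, we get maps
\[
\epsilon : \Xi_\theta(j+2) \to \fu_\theta(j)^* .
\]

\emph{Step 1: the image of $\epsilon$ contains that of the transpose of $\mathrm{ad}(e)$.}
Let $\Sigma_t$ be the union of the $\rS^M_\nu \subset \Gr_M^{(\theta)}$ with $\la \nu,\rho \ra=t$, and let $\Sigma=\Sigma_{t-1} \cup \Sigma_t$. Let $x$ be an element of
\[
\sH^{2t-2}_c(\oCF^\theta \cap p^{-1}\Sigma_{t-1},\bk) = \sH^{2t-2}_c(\Sigma_{t-1},\cK^\theta_0) \subset \Dist_\theta
\]
which is killed by the transpose of $\partial_1$. Then $x$ lifts to $\sH_c^{2t-2}(\oCF^\theta \cap p^{-1}\Sigma,\bk)$. By Lemma~\ref{lem:c-zero}, $c$ annihilates the lift, and hence its image in $\sH^\bullet_c(\Sigma,\cK^\theta_0)$.

By (S2), the latter space is the sum of the weight spaces of $\Dist_\theta$ of heights $t-1$ and $t$. As it is a subquotient of the total cohomology, $c$ acts on it by $e$. So $e \cdot x=0$.

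Dually, the image of the transpose of $e$ on $\sB'$ is contained in the ideal generated by $\partial_1(\Xi)$. Projecting to indecomposables proves the claim.

\emph{Step 2: the page $E_2$.}
The source and target of $\epsilon$ have dimensions $n_{\theta,j+2}$ and $n_{\theta,j}$. By Step 1 and (L), $\epsilon$ is surjective for $j \leq -1$ and injective for $j \geq -1$. Hence $\coker \epsilon$ lies in the pieces $\fu_\theta(j)^*$ with $j \geq 0$, and $\ker \epsilon$ in the pieces $\Xi_\theta(-j)$ with $j \geq 0$. In both cases the dimension is $n_{\theta,j}-n_{\theta,j+2}$.

Choose a graded complement $\Xi'$ to $\ker \epsilon$. The image under $\partial_1$ of a basis of $\Xi'$ is part of a set of polynomial generators of $\sB'$. Dividing by $\Xi'$ and $\partial_1 \Xi'$ therefore gives a quasi-isomorphism of differential graded algebras
\[
E_1 \to \Sym(\coker \epsilon) \otimes \textstyle\bigwedge(\ker \epsilon).
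\]
The differential on the right is zero: it maps $\ker \epsilon$ to the part of $\Sym(\coker \epsilon)$ where $j \leq -2$, which vanishes. So the right-hand side is $E_2$.

\emph{Step 3: conclusion.}
The generators of $E_2$ have $m \leq 1$, so $\partial_r=0$ for $r \geq 2$. Thus the monomials in lifts of these generators, square-free in the odd ones, form a basis of $\sR$. Since (L) holds over $\Q_\ell$, Remark~\ref{rmk:squares} shows that $\sR$ is free.
\end{proof}

\subsection{Stalks in good characteristic}

Define polynomials $\Pi^\theta(q)$, independent of $\bk$, by
\[
\sum_{\theta \in \Lambda_+} \Pi^\theta(q)\, y^\theta = \prod_{\theta \neq 0} \prod_{j \geq 0} \bigl( 1-q^{j+2} y^\theta \bigr)^{-(n_{\theta,j}-n_{\theta,j+2})} .
\]
The exponent $n_{\theta,j}-n_{\theta,j+2}$ is the multiplicity, in characteristic $0$, of the simple module of dimension $j+1$ in $\fu_\theta$ for a principal $\mathfrak{sl}_2$ of $M^\vee$.

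\begin{thm}
\label{thm:bar}
Assume that $\mathrm{char}(\bk)$ is good for $G$, or more generally that {\rm (L)} holds. At a point $y$ of $\bBun_P$ or of $\bZas{}^\theta$ with defect $\sum_i \theta_i x_i$, we have
\[
\sum_m \dim \cH^m(\bcL)_y \cdot q^m = \prod_i q^{d_{\theta_i}}\, \Pi^{\theta_i}(q^{-1}).
\]
\end{thm}

\begin{proof}
Set $\delta(\theta)=-d_\theta$, and let $\theta \neq 0$. The support condition along the line $\bar s(\Delta)$ shows that $\sA_\theta$ is in degrees $\geq \delta(\theta)+2$. By Lemma~\ref{lem:lower}, $\sB_\theta$ is in degrees $\leq \delta(\theta)$. Together with Lemma~\ref{lem:Kunneth} and Proposition~\ref{prop:R}, this shows that Lemma~\ref{lem:transgression}(2) applies to $K$. Hence $\sA$ is polynomial, with $n_{\theta,j}-n_{\theta,j+2}$ generators of weight $\theta$ and degree $-d_\theta+j+2$ for each $j \geq 0$. This is the formula at the point $\bar s(0)$. The general case follows from (Z5).
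\end{proof}

\subsection{Bad primes}

\begin{thm}
\label{thm:bad}
Assume that $\mathrm{char}(\bk)=\ell$ is bad for $G$. There is a parabolic subgroup $P$ such that some stalk of $\IC_{\bBun_P}$ has larger total dimension than in characteristic $0$.
\end{thm}

\begin{proof}
Let $\alpha$ be a simple root not in $M$, and $\theta$ the image of $\alpha^\vee$. Then $\bCF{}^\theta = \oCF^\theta \sqcup \{\bar s(0)\}$. By the contraction principle and duality, $\sA_\theta$ and $\sB_\theta$ have the same dimension. The map $\sA_\theta \to \sB_\theta$ vanishes for degree reasons, so
\[
\dim \sH^\bullet_c(\oCF^\theta,\bk) = 2 \dim \sA_\theta .
\]
It suffices to make the left-hand side larger than in characteristic $0$. Set $\Omega=p_! \bk_{\oCF^\theta}$. Theorem~\ref{thm:tilde} and (Z3) give a distinguished triangle
\[
\Omega \to \sS(\fu_\theta) \xrightarrow{\eta} \cA[2] \xrightarrow{+1}, \qquad \cA = (\D\, \Sat(\fu_\theta))[-d_\theta].
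\]

Suppose first that $\fu_\theta$ is simple and that $e$ acts nontrivially on it. By Lemma~\ref{lem:c-zero}, the morphism $c : \sS(\fu_\theta) \to \sS(\fu_\theta)[2]$ vanishes on $\Omega$. So it factors as $h[2] \circ \eta$, for some $h : \cA \to \sS(\fu_\theta)$. This is a nonzero map between simple objects, hence an isomorphism. Taking cohomology, we find that
\[
\dim \sA_\theta = \dim \ker (e : \fu_\theta \to \fu_\theta).
\]

This applies in the following cases. The second column gives the subdiagram formed by $\alpha$ and the simple roots of $M$. The module $\fu_\theta$ has the character shown, up to dualizing some factors, and is simple in characteristic $\ell$.
\[
\begin{array}{c|c|c|c|c|c}
\ell & \text{diagram} & M & \fu_\theta & \dim \fu_\theta/\ell & \dim\ker e \text{ in char. } 0 \\ \hline
2 & D_4 & 3A_1 & \bk^2 \otimes \bk^2 \otimes \bk^2 & 4 & 3 \\
2 & G_2 & A_1 & \Sym^3 \bk^2 & 2 & 1 \\
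3 & F_4 & A_2+A_1 & \Sym^2 \bk^3 \otimes \bk^2 & 4 & 3 \\
3 & E_6 & 2A_2+A_1 & \bk^3 \otimes \bk^3 \otimes \bk^2 & 6 & 5 \\
5 & E_8 & A_4+A_3 & \bigwedge^2 \bk^5 \otimes \bk^4 & 8 & 7
\end{array}
\]
For $G_2$ and $F_4$, the root $\alpha$ is short. In each row the $r_i$ are prime to $\ell$, and the factors of $M$ have type $A_n$ with $n<\ell$. Hence $e \neq 0$ and $e^\ell=0$ on $\fu_\theta$. So the kernel of $e$ has dimension at least $\dim \fu_\theta/\ell$, which exceeds the last column, namely $\max_j n_{\theta,j}$.

Next suppose that there are simple roots $\alpha,\beta$ with $\la \alpha^\vee,\beta \ra=-1$ and $\la \beta^\vee,\alpha \ra=-\ell$, and take $M$ with the single simple root $\beta$. Then $\dim \fu_\theta=2$, and the triangle shows that $\Omega$ is supported on the orbit $\mathbb{P}^1$ of $[z^{\alpha^\vee}]$. The fiber of $p$ in $\oCF^\theta$ over this point is $\rS^-_0 \cap \rS_{\alpha^\vee} \cong \Gm$, on which $T$ acts through $-\alpha$. By $M$-equivariance, the preimage of $\mathbb{P}^1$ is a $\Gm$-torsor of degree $\pm \ell$. Its compactly supported cohomology has dimension $4$ over $\bk$, and $2$ in characteristic $0$.

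The last case covers $\ell=2$ in types $B$, $C$, $F_4$, and $\ell=3$ in type $G_2$. For every other pair consisting of a simple type and a bad prime, the Dynkin diagram contains one from the table for that prime.
\end{proof}

\appendix

\section{A transgression lemma}
\label{sec:app}

For each $\theta \in \Lambda_+$, let $K_\theta$ be a complex of $\bk$-vector spaces with a filtration
\[
K_\theta=\Fil^0 \supset \cdots \supset \Fil^{|\theta|} \supset \Fil^{|\theta|+1}=0,
\]
such that $\sH^\bullet(\gr\, K_\theta)$ is finite dimensional and $K_0=\bk$. Assume given filtered maps $K_{\theta_1} \otimes K_{\theta_2} \to K_{\theta_1+\theta_2}$ which make $\sH^\bullet(\gr\, K)$ and $\sB=\sH^\bullet(K)$ associative graded-commutative algebras. Over a field, morphisms in the filtered derived category are represented by filtered chain maps, and we choose such representatives. Set
\[
\sR=\sH^\bullet(\gr^0 K), \qquad \sA=\bigoplus_\theta \sH^\bullet(\Fil^{|\theta|} K_\theta).
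\]
Any additional grading preserved by these data is preserved by the constructions below.

\begin{lem}
\label{lem:transgression}
Assume that multiplication $\sR \otimes \sA \to \sH^\bullet(\gr\, K)$ is bijective. Assume also that there is an additive map $\delta : \Lambda_+ \to \Z$ such that, for $\theta \neq 0$, $\sA_\theta$ is in degrees $\geq \delta(\theta)+2$ and $\sB_\theta$ is in degrees $\leq \delta(\theta)$.
\begin{enumerate}
\item Suppose that $\sA$ and $\sB$ are polynomial algebras on even generators $(a_i)$ and $(b_j)$. Then there are elements $\xi_i \in \sR$, with the weight of $a_i$ and degree one less, such that the monomials in the $\xi_i$ and the images of the $b_j$, square-free in the $\xi_i$, form a basis of $\sR$.
\item Suppose that $\sR$ is free, and that in each weight $\theta$ its even generators have degree $\leq \delta(\theta)$ and its odd generators have degree $\geq \delta(\theta)+1$. Then $\sA$ and $\sB$ are polynomial on even generators. The generators of $\sA$ correspond to the odd generators of $\sR$, with the same weight and degree one more.
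\end{enumerate}
\end{lem}

\begin{proof}
Take any families of even homogeneous elements $a_i \in \sA$ and $b_j \in \sB$ of nonzero weights, and represent them by cycles. The map $\sA_\theta \to \sB_\theta$ is zero for $\theta \neq 0$, so $a_i=d\xi_i$ for some $\xi_i \in K$. Form the Koszul complex $\Kos=\Sym(a,b) \otimes \bigwedge(\xi)$, filtered by the value of $|\cdot|$ on the total weight of the $a$'s.

For a single index $i$ we have
\[
\Sym(a_i) \otimes {\textstyle\bigwedge}(\xi_i) = \bk \oplus \bigoplus_{n \geq 0} [\bk \xi_i \to \bk a_i] \otimes (\bk a_i)^{\otimes n}.
\]
So $\Kos$ is a direct sum of tensor products of the filtered complexes $\bk a_i$, $\bk b_j$ and $[\bk \xi_i \to \bk a_i]$. Each of these maps to $K$. Multiplying the factors of each summand in a fixed order, we obtain a filtered chain map
\[
\psi : \Kos \to K .
\]
On $\sH^\bullet(\gr\, \Kos)=\gr\, \Kos$ and on $\sH^\bullet(\Kos)=\Sym(b)$, it sends each monomial to the corresponding product.

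We make the following observation. Suppose that $\psi$ is a filtered quasi-isomorphism in all weights $\theta'$ with $|\theta'|<|\theta|$. Then, by the first assumption, $\gr^m \psi_\theta$ is a quasi-isomorphism for $0<m<|\theta|$. Let $Q_{\sA}$, $Q_{\sB}$, $Q_{\sR}$ be the cones of $\Fil^{|\theta|} \psi_\theta$, $\psi_\theta$ and $\gr^0 \psi_\theta$. They fit in a distinguished triangle
\begin{equation}
\label{eqn:cones}
Q_{\sA} \to Q_{\sB} \to Q_{\sR} \xrightarrow{+1}.
\end{equation}

To prove (1), take for $(a_i)$ and $(b_j)$ the given generators. Then $Q_{\sA}$ and $Q_{\sB}$ are acyclic, hence so is $Q_{\sR}$. By induction on $|\theta|$, $\psi$ is a filtered quasi-isomorphism, which proves the claim.

To prove (2), we construct the generators by induction on $|\theta|$. Suppose they have been chosen in the weights $\theta'$ with $|\theta'|<|\theta|$, so that in these weights $\psi$ is a filtered quasi-isomorphism and the $b_j$, $\xi_i$ give free generators of $\sR$. Form~\eqref{eqn:cones} using these generators only.

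Then $\sH^\bullet(Q_{\sR})$ is the space of indecomposables of $\sR$ in weight $\theta$. The complex $Q_{\sB}$ is in degrees $\leq \delta(\theta)$. The complex $Q_{\sA}$ is in degrees $\geq \delta(\theta)+2$, because products of at least two $a_i$'s are in degrees $\geq \delta(\theta)+4$. Hence $\sH^\bullet(Q_{\sB})$ is the part of $\sH^\bullet(Q_{\sR})$ in degrees $\leq \delta(\theta)$, and $\sH^\bullet(Q_{\sA})[1]$ is the part in degrees $\geq \delta(\theta)+1$.

By hypothesis, $\sH^\bullet(Q_{\sA})$ and $\sH^\bullet(Q_{\sB})$ are therefore both even. So the maps $\Sym(a)_\theta \to \sA_\theta$ and $\Sym(b)_\theta \to \sB_\theta$ are injective, and these spaces are their cokernels. Adjoin lifts of bases of the cokernels as new generators. By~\eqref{eqn:cones}, the new map $\psi$ is a filtered quasi-isomorphism in weight $\theta$. In particular the new $b_j$ and $\xi_i$ span the indecomposables of $\sR_\theta$. Their number is the dimension of this space, so they are free generators, and the induction continues.
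\end{proof}

\begin{thebibliography}{99}

\bibitem{adr} P.~Achar, G.~Dhillon, and S.~Riche, \emph{Modular intersection cohomology of Drinfeld's compactifications}, preprint arXiv:2505.17953.

\bibitem{arider} P.~Achar and L.~Rider, \emph{Parity sheaves on the affine Grassmannian and the Mirkovi\'c--Vilonen conjecture}, Acta Math. \textbf{215} (2015), 183--216.

\bibitem{bkk} P.~Baumann, J.~Kamnitzer, and A.~Knutson, \emph{The Mirkovi\'c--Vilonen basis and Duistermaat--Heckman measures}, Acta Math. \textbf{227} (2021), 1--101.

\bibitem{br} P.~Baumann and S.~Riche, \emph{Notes on the geometric Satake equivalence}, in Lecture Notes in Math. 2221, Springer, 2018; arXiv:1703.07288.

\bibitem{braden} T.~Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups \textbf{8} (2003), 209--216.

\bibitem{bfg} A.~Braverman, M.~Finkelberg, and D.~Gaitsgory, \emph{Uhlenbeck spaces via affine Lie algebras}, in The unity of mathematics, Progr. Math. 244, Birkh\"auser, 2006.

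\bibitem{bfgm} A.~Braverman, M.~Finkelberg, D.~Gaitsgory, and I.~Mirkovi\'c, \emph{Intersection cohomology of Drinfeld's compactifications}, Selecta Math. \textbf{8} (2002), 381--418.

\bibitem{bfgm-err} A.~Braverman, M.~Finkelberg, D.~Gaitsgory, and I.~Mirkovi\'c, \emph{Erratum to: Intersection cohomology of Drinfeld's compactifications}, Selecta Math. \textbf{10} (2004), 429--430.

\bibitem{bg} A.~Braverman and D.~Gaitsgory, \emph{Geometric Eisenstein series}, Invent. Math. \textbf{150} (2002), 287--384.

\bibitem{dl} G.~Dhillon and S.~Lysenko, \emph{Semi-infinite parabolic IC-sheaf II: the Ran space version}, preprint arXiv:2508.01527.

\bibitem{ffkm} B.~Feigin, M.~Finkelberg, A.~Kuznetsov, and I.~Mirkovi\'c, \emph{Semi-infinite flags II}, Amer. Math. Soc. Transl. Ser. 2, vol.~194, 1999, 113--148.

\bibitem{gaitsgory-Ran} D.~Gaitsgory, \emph{The semi-infinite intersection cohomology sheaf II: the Ran space version}, arXiv:1708.07205.

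\bibitem{hs} D.~Hansen and P.~Scholze, \emph{Relative perversity}, Commun. Am. Math. Soc. \textbf{3} (2023); arXiv:2109.06766.

\bibitem{jantzen} J.~C.~Jantzen, \emph{Representations of algebraic groups}, second edition, Amer. Math. Soc., 2003.

\bibitem{jantzen-nilp} J.~C.~Jantzen, \emph{Nilpotent orbits in representation theory}, in Lie theory, Progr. Math. 228, Birkh\"auser, 2004.

\bibitem{juteau} D.~Juteau, \emph{Modular representations of reductive groups and geometry of affine Grassmannians}, preprint arXiv:0804.2041.

\bibitem{mr} C.~Mautner and S.~Riche, \emph{Exotic tilting sheaves, parity sheaves on affine Grassmannians, and the Mirkovi\'c--Vilonen conjecture}, J. Eur. Math. Soc. \textbf{20} (2018), 2259--2332.

\bibitem{mv} I.~Mirkovi\'c and K.~Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. \textbf{166} (2007), 95--143.

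\bibitem{premet} A.~Premet, \emph{Nilpotent orbits in good characteristic and the Kempf--Rousseau theory}, J. Algebra \textbf{260} (2003), 338--366.

\bibitem{richarz} T.~Richarz, \emph{Spaces with $\Gm$-action, hyperbolic localization and nearby cycles}, J. Algebraic Geom. \textbf{28} (2019), 251--289.

\bibitem{rs} S.~Riche and Q.~Situ, \emph{Parabolic semiinfinite sheaves on affine flag varieties}, preprint arXiv:2611.14378.

\bibitem{yz} Z.~Yun and X.~Zhu, \emph{Integral homology of loop groups via Langlands dual groups}, Represent. Theory \textbf{15} (2011), 347--369.

\bibitem{zeeman} E.~C.~Zeeman, \emph{A proof of the comparison theorem for spectral sequences}, Proc. Cambridge Philos. Soc. \textbf{53} (1957), 57--62.

\end{thebibliography}

\end{document}
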